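\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cN{\mathcal N}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\mm{\mathfrak m}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{WEAKLY SPECIAL MANIFOLDS WHOSE ENTIRE CURVES ARE ALL VERTICAL}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Summary:} Campana and P\u aun proved that entire curves are degenerate on certain weakly special threefolds of Bogomolov and Tschinkel. We treat the same construction over any projective manifold $Y$ of any dimension $n\ge2$, for a general pencil of large degree and any multiplicity $m\ge2$. On the resulting manifold $X$, every entire curve lies in a fibre of $X\to Y$, and the Kobayashi pseudodistance is the pull-back of a distance on $Y$. There is no exceptional set. The main step is a second main theorem with the optimal leading term: for a general hypersurface of large degree $d$ in $\PP^N$ and every nonconstant entire curve, the transverse intersections alone contribute at least $(1-C_N/\log d)\,d\,T(r)$ to the counting function, up to the usual error term.

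\section*{Introduction}

A complex projective manifold is \emph{weakly special} if no finite \'etale cover of it dominates a positive-dimensional variety of general type. It is \emph{special} if it has no fibration whose orbifold base is of general type \cite{Ca}. Bogomolov and Tschinkel \cite{BT} showed that the second condition is strictly stronger. They start from a pencil of curves on a surface $Y$ with $\kappa(Y)=1$, and pull back by this pencil an elliptic surface having one multiple fibre, of multiplicity $m$.

Campana and P\u aun \cite{CP} found, among these threefolds, some on which the nonconstant projections of entire curves all lie in a fixed curve $\Gamma$ of the base. They need a cyclic cover of $Y$ with $c_1^2>c_2$. Rousseau, Turchet and Wang \cite{RTW} gave quasi-projective examples with $m$ large, extended to higher dimensions in \cite{GRTW}. Bartsch, Campana, Javanpeykar and Wittenberg \cite{BCJW} built weakly special threefolds whose orbifold base is a hyperbolic curve. Very recently Guo, Hou and Xie proved the Green--Griffiths--Lang conjecture and the sharp truncated second main theorem for surfaces \cite{GHX1,GHX2}. The latter gives a curve $\Gamma$ for every Bogomolov--Tschinkel threefold. Both conjectures remain open from dimension three on.

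We allow a base $Y\subset\PP^N$ of any dimension $n\ge2$, with no condition on its invariants. For a general pencil of degree $d\ge d_0(N)$ and every $m\ge2$, we show that \emph{all} entire curves are contracted by the projection to $Y$, and that the Kobayashi pseudodistance descends to a distance on all of $Y$ (Theorem \ref{main}).

This follows from a statement on $\PP^N$ (Theorem \ref{smt}). Let $F,G$ be general forms of large degree $d$. For any nonconstant entire curve $f$, let $\cN^\pitchfork$ count the simple zeros of $F(f)$ at which $G(f)\ne0$. Then
$$\Bigl(1-\frac{C_N}{\log d}\Bigr)\,d\,T(r)\le \cN^\pitchfork(r)+o(T(r))$$
outside a set of finite measure. The leading term $d$ is optimal, by the first main theorem. For general hypersurfaces and $N\ge3$, the closest results we know are those of Huynh--Vu--Xie \cite{HVX} and Brotbek--Deng \cite{BD}. They bound the truncated counting function from below by $T(r)$, which excludes orbifold curves only when $m$ is of the order of $d$. For $m=2$ one needs more than $\frac12dT(r)$. The sharp degree bounds of \cite{GHX3} concern curves that lie in, or omit, a hypersurface.

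The method is as follows. We write $F(f)/G(f)=vw^2$, where $v$ has simple zeros. This lifts $f$ to a hypersurface in the product of a projective space and a fixed toric surface. The idea of trading truncation for a factorization is Vojta's \cite{Vo}. On this hypersurface we construct logarithmic jet differentials by Demailly's averaging over jet orders \cite{De}, with constants depending only on the dimension. Our argument is algebraic, as is Cadorel's \cite{Cad}, and uses a Casimir trace estimate, as does \cite{GHX2}. We then remove the base locus by Siu's slanted vector fields \cite{Si,Me,Da}. The point is that the torus action supplies such fields \emph{with no pole along the toric factor}, where a pole would cost a multiple of $dT(r)$. Finally the technique of Riedl and Yang \cite{RY} removes the exceptional set.

We do not reach the statement one would most like, namely degeneracy for every pencil with orbifold base of general type when $n\ge3$. Our proof uses both the genericity of the pencil and the size of its degree.

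\section{Special manifolds}

We use two facts from \cite{Ca}. First, a projective manifold $X$ is not special if and only if some $\Omega_X^p$, $p>0$, contains a line bundle of Iitaka dimension $p$. The map defined by such a line bundle is a fibration of general type. Second, $X$ has a fibration, unique up to birational equivalence, whose general fibres are special and which is either constant or of general type. It is called the \emph{core}.

Campana conjectures that the images under the core of entire curves are either points or contained in a fixed proper algebraic subset. He also conjectures that the Kobayashi pseudodistance $d_X$ comes from a pseudodistance on the base which is a distance on a dense Zariski open set.

\section{The Bogomolov--Tschinkel construction}

\subsection{Statement}

Let $V_d$ be the space of forms of degree $d$ on the projective space under consideration. ``General'' means in a dense Zariski open set. We fix the following data.

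\medskip
BT1. A connected projective manifold $Y\subset\PP^N$ of dimension $n\ge2$, with hyperplane class $H$.

BT2. A simply connected, relatively minimal projective elliptic surface $\eta=\eta_0/\eta_1:E\to\PP^1$, whose only multiple fibre lies over $0$ and has multiplicity $m\ge2$.

\medskip\noindent
For $F,G\in V_d$ put
$$X=\{F\eta_1=G\eta_0\}\subset Y\times E,$$
and let $\pi:X\to Y$ be the projection.

\begin{theorem}\label{main}
There is an integer $d_0(N)$, depending only on $N$, such that for $d\ge d_0(N)$ and general $(F,G)\in V_d^2$ the following hold.

1. $X$ is a manifold of dimension $n+1$ with $\pi_1(X)\cong\pi_1(Y)$. It is not special, and $\pi$ is its core. It is weakly special if $Y$ is.

2. For every holomorphic map $h:\C\to X$, the map $\pi\circ h$ is constant.

3. $d_X=\pi^*\delta$, where $\delta$ is a distance on $Y$ defining its usual topology.

4. There is $\epsilon>0$ such that $2g(C)-2\ge\epsilon\deg(\pi\circ h)^*H$ for every smooth projective curve $C$ and every $h:C\to X$ with $\pi\circ h$ nonconstant.
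\end{theorem}

Assertion 1 follows the arguments of \cite{BT,CP} and is proved next. The others are deduced in \S3 from the inequality of \S4.

\subsection{The construction}

Choose $(F,G)$ so that the base locus of the pencil on $Y$ is smooth of codimension two, and the members lying over the critical values of $\eta$ are smooth. Let $\beta:B\to Y$ be the blow-up of the base locus, $R$ the exceptional divisor, and $D$ the fibre of $F/G:B\to\PP^1$ over $0$. Then $X=B\times_{\PP^1}E$ is smooth, and $\varphi:X\to B$ is an elliptic fibration with multiple fibres exactly over $D$.

The kernel of $\pi_1(B\setminus D)\to\pi_1(B)=\pi_1(Y)$ is normally generated by a meridian of $D$. This meridian can be drawn on an exceptional line of $\beta$, which meets $D$ once, so it is trivial. Over $B\setminus D$ every fibre of $\varphi$ has a reduced component. By \cite[Lemma 1.5]{No}, the kernel of the surjection $\pi_1(\varphi^{-1}(B\setminus D))\to\pi_1(Y)$ comes from a smooth fibre. We may take this fibre in $\{y\}\times E\subset X$, with $y$ a base point. Since $E$ is simply connected, $\pi_1(X)\cong\pi_1(Y)$.

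Every finite \'etale cover $X'$ of $X$ therefore comes from a cover $Y'$ of $Y$. A dominant rational map from $X'$ to a variety of general type contracts the elliptic fibres, so it factors through $Y'$. Thus $X$ is weakly special if $Y$ is.

Finally, the line bundle $\varphi^*(K_B+(1-\frac1m)D)$ injects into $\Omega_X^n$, and
$$K_B+\Bigl(1-\frac1m\Bigr)D\sim_{\mathbb Q}\beta^*\Bigl(K_Y+\Bigl(1-\frac1m\Bigr)dH\Bigr)+\frac1mR.$$
As $K_Y+(n+1)H$ is nef, this class is big for $d>2(N+1)$. So $\varphi$ is of general type and has special general fibres. It is the core, and so is the birationally equivalent map $\pi$. This proves assertion 1.

\subsection{Examples}

For $E$ one may take a Halphen surface of index $m$, which is rational. Taking $Y=\PP^n$ gives simply connected weakly special examples in every dimension $n+1\ge3$. Since the condition on $(F,G)$ is Zariski open, $X$ can be defined over any number field over which $Y$ and $\eta$ are.

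If $Y$ is a simply connected surface with $\kappa(Y)=1$, we obtain the threefolds of \cite{BT}. The conditions of \cite{CP} on divisibility by $m$ and on Chern numbers are not needed. Moreover the curve $\Gamma\subset B$ is now known: it is $R$. It cannot be smaller, because $E$ carries entire curves not contained in a fibre of $\eta$ (see \S3).

\section{Metric and algebraic hyperbolicity}

Take $d_0(N)>2(N+1)$ with $\log d_0(N)>C_N$, and let $(F,G)$ also satisfy Theorem \ref{smt}. We use Brody's argument, as in \cite{CW}.

\begin{lemma}\label{brody}
Let $\mathcal D$ be the set of holomorphic maps $g$ from the unit disc to $\PP^N$ such that $F(g)$ has no simple zero outside the zeros of $G(g)$. Then the Fubini--Study norm of $g'(0)$ is bounded on $\mathcal D$.
\end{lemma}

\begin{proof}
Otherwise, affine reparametrizations of elements of $\mathcal D$ converge locally uniformly to a nonconstant entire curve $f$. By Theorem \ref{smt}, $F(f)$ has a simple zero at which $G(f)\ne0$. By Hurwitz's theorem so do the approximating maps, a contradiction.
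\end{proof}

If $h$ is a disc in $X$, then $\pi\circ h\in\mathcal D$. Indeed, where $G\ne0$ we have $F/G=\eta$, and $\eta^*(0)$ is divisible by $m$. So $\pi\circ h$ is uniformly Lipschitz from the Poincar\'e metric to the Fubini--Study metric. Applied to large discs this gives assertion 2. Applied to the universal cover of $C$, it gives assertion 4 by Gauss--Bonnet. It also shows that $d_X(x,x')$ is at least a fixed positive multiple of the Fubini--Study distance from $\pi(x)$ to $\pi(x')$.

A fibre of $\pi$ is either a fibre of $\eta$, hence a connected union of rational or elliptic curves, or a copy of $E$. A simply connected projective elliptic surface is dominable by $\C^2$ \cite{BL}. So $E$ carries an entire curve with nonconstant image in $\PP^1$. This curve meets all fibres but at most two, and $d_E\equiv0$ by continuity. Hence $d_X$ vanishes on the fibres of $\pi$ and descends to a continuous distance on $Y$. This proves assertion 3.

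\begin{remark}
Only contact of order \emph{at least} two is used in Lemma \ref{brody}. So the orbifold $(\PP^N,\frac12\{F=0\})$ is Kobayashi hyperbolic in Campana's non-classical sense. Likewise, assertions 2 and 4 hold for any fibration $E\to\PP^1$ of a projective manifold whose fibre over $0$ has no reduced component, such as those of \cite{BCJW}.
\end{remark}

\section{Hyperbolicity, quantitative version}

\subsection{Objective}

Let $f:\C\to\PP^N$ be nonconstant, identified with a holomorphic lift to $\C^{N+1}\setminus\{0\}$. Write $\langle\cdot\rangle_r$ for the mean over $|z|=r$, and $T(r)=\langle\log\|f\|\rangle_r$. Counting functions are integrated from $1$ to $r$. We denote by $S(r)$ any term which is $o(T(r))$ outside a set of finite measure. Recall that $\cN^\pitchfork$ counts the points where $F(f)$ has a simple zero and $G(f)\neq0$.

\begin{theorem}\label{smt}
For each $N\ge1$ there is $C_N>0$ with the following property. If $\log d>C_N$ and $(F,G)\in V_d^2$ is general, then every nonconstant $f:\C\to\PP^N$ satisfies $F(f)G(f)\not\equiv0$ and
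\begin{equation}\label{ineq}
\Bigl(1-\frac{C_N}{\log d}\Bigr)\,d\,T(r)\le \cN^\pitchfork(r)+S(r).
\end{equation}
\end{theorem}

The manifold $Y$ plays no further role. Until the second step of \S4.5 we work on $\PP^n$, where now $n=2N$, and we put $q=n+1$.

\subsection{An auxiliary variety}

Consider the torus with coordinates $(v,w)$, and put $\psi=vw^2$. Let $\Sigma$ be the smooth projective toric surface whose rays, written as $(\operatorname{ord}v,\operatorname{ord}w)$, are
$$\pm(1,0),\quad\pm(0,1),\quad\pm(-1,1),\quad\pm(-2,1),\quad\pm(-3,1).$$
Let $D^\circ$ be the sum of the divisors of the rays $(1,0),(0,1),(-1,0)$, and $\partial$ the sum of the seven others. Thus $K_\Sigma+\partial\sim-D^\circ$. The fan shows the following.

\medskip
(a) $\psi:\Sigma\to\PP^1$ is a morphism, and $D^\circ\subset\psi^{-1}\{0,\infty\}$. We put $\Phi=\psi^*(\infty)$.

(b) $\Sigma\setminus\partial$ contains $U=(\PP^1_v\times\C_w)\setminus\{(\infty,0)\}$. On $U$ we have $D^\circ-\Phi=\{v=0\}+\{w=0\}$.

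(c) The closure of the curve $w\psi=1$ misses $D^\circ$, since it ends in the open orbits of the rays $\pm(-3,1)$.

\medskip
Fix an effective invariant very ample divisor $A_\Sigma$ such that $\Omega_\Sigma(\log\partial)(A_\Sigma)$ and $\cO(A_\Sigma+D^\circ-\Phi)$ are globally generated. None of these data depends on $d$.

Let $\mathcal P\subset V_d^2$, $d\ge2$, be the open set of pairs defining smooth hypersurfaces that meet transversally. Write $\psi=\psi_0/\psi_1$, with $\psi_0,\psi_1$ sections of $\cO(\Phi)$. For $(F,G)\in\mathcal P$ set
$$Z=Z_{F,G}=\{F\psi_1=G\psi_0\}\subset\PP^n\times\Sigma.$$
Divisors and their pull-backs to $Z$ are denoted by the same letter.

\begin{lemma}\label{aux}
$Z$ is smooth of dimension $q$ and transverse to the toric strata. It contains $Z^\circ=(\PP^n\setminus\{FG=0\})\times\C^*_w$ as a dense open set, and
$$K_Z+\partial\sim(d-n-1)H+\Phi-D^\circ.$$
If $\Omega=\Omega_Z(\log\partial)$ and $A=q(dH+A_\Sigma)$, then $\Omega(A)$ and $\Omega^\vee(A)$ are globally generated.
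\end{lemma}

\begin{proof}
Where $\psi\in\{0,\infty\}$, or where $F=G=0$, the equation has nonzero differential along $\PP^n$. Elsewhere it has nonzero derivative along an invariant vector field of $\Sigma$. This gives smoothness and transversality. The complement of $Z^\circ$ then has dimension at most $n$, so $Z^\circ$ is dense. The formula is adjunction.

Put $A_1=dH+A_\Sigma$. As $\Omega$ is a quotient of $\Omega_{\PP^n}\oplus\Omega_\Sigma(\log\partial)$, the bundle $\Omega(A_1)$ is globally generated. So is $\cO(A_1-K_Z-\partial)$. We conclude from $\Omega^\vee=\Lambda^{q-1}\Omega\otimes\cO(-K_Z-\partial)$.
\end{proof}

\subsection{Jet differentials with logarithmic poles}

Let $J_k(Z,\partial)$ be the logarithmic $k$-jet bundle \cite{DL}, and $\mathcal E_{k,M}$ the sheaf of functions on it of weighted degree $M$. This sheaf has a filtration with graded pieces $\bigotimes_{j=1}^k\operatorname{Sym}^{l_j}\Omega$, where $\sum jl_j=M$. Put $h_k=1+\frac12+\dots+\frac1k$. What matters in the next statement is that $c_q$ does not depend on $Z$.

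\begin{proposition}\label{morse}
For each $q\ge2$ there is $c_q>0$ with the following property. Let $Z$ be a projective manifold of dimension $q$, $\partial$ a simple normal crossing divisor, and $\Omega=\Omega_Z(\log\partial)$. Let $A$ be very ample, with $\Omega(A)$ and $\Omega^\vee(A)$ globally generated. Then for every $k\ge1$ and all large $M$,
$$H^0\bigl(Z,\mathcal E_{k,M}(-a(K_Z+\partial)+bA)\bigr)\ne0,\qquad a=\Bigl\lfloor\frac{Mh_k}{kq}\Bigr\rfloor,\quad b=\Bigl\lceil\frac{c_qM}k\Bigr\rceil.$$
\end{proposition}

\begin{proof}
The graded bundle of $\mathcal E_{k,M}\otimes(\det\Omega)^{-a}$ is associated with a representation $W$ of $GL_q$. A basis of $W$ is given by the monomials $\prod\xi_{ij}^{l_{ij}}$, $1\le i\le q$, $1\le j\le k$, with $\sum jl_{ij}=M$. Such a monomial has weight $\nu$, where $\nu_i=\sum_jl_{ij}-a$.

\emph{The weights are small.} Choose the monomial uniformly at random. As $M\to\infty$, the point $(jl_{ij}/M)$ converges in law to a uniform point $(t_{ij})$ of the standard simplex. So $kq\nu_i/M$ converges, with all its moments, to $X_i=kq\sum_jt_{ij}/j-h_k$. Write $t_{ij}=e_{ij}/(kq\sigma)$, where the $e_{ij}$ are independent exponential variables of mean one and $\sigma$ is their average. Then $\sigma$ is independent of $(t_{ij})$, and
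$$\sigma X_i=\sum_j\frac{e_{ij}-1}j-h_k(\sigma-1).$$
This is a linear combination of independent centred exponential variables. Its coefficients have $\ell^2$-norm at most $\pi/\sqrt6+h_k/\sqrt{kq}\le3$. By the Marcinkiewicz--Zygmund inequality its $L^q$-norm is bounded in terms of $q$. Since $\mathbb E\sigma^q\ge1$, so is that of $X_i$.

\emph{The highest weights are small.} Let $S_\mu$ be the irreducible representation of highest weight $\mu$. Denote traceless parts by $\circ$, and the half sum of the positive roots by $\varrho$. The trace form of $S_\mu$ on $\mathfrak{sl}_q$ is a multiple of the standard one. Comparing its traces on a Cartan subalgebra and on $\mathfrak{sl}_q$, we see that the mean of $|\nu^\circ|^2$ over the weights of $S_\mu$ is
$$\frac{q-1}{q^2-1}\,(\mu^\circ,\mu^\circ+2\varrho)\ge\frac{|\mu^\circ|^2}{q+1}.$$
All these weights have the same trace as $\mu$. So the mean of $|\nu|^2$ is at least $|\mu|^2/(q+1)$, and the mean of $|\nu|^q$ is at least $|\mu|^q/(q+1)^{q/2}$.

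Put $\|\mu\|=\sum|\mu_i|$, and weight the irreducible summands of $W$ by their dimensions. We have shown that for large $M$ the mean of $\|\mu\|^q$ is at most $u^q$, where $u=\kappa M/k$ and $\kappa>0$ depends only on $q$. In particular, at least half of $\dim W$ comes from summands with $\|\mu\|\le2u$. Set $c_q=6\kappa$.

\emph{Cohomology.} Let $\cG=S_\mu\Omega$, of rank $\rho$, and let $e=\|\mu\|$. The bundle $\cG$ is a direct summand of a tensor product of $e$ factors $\Omega$ or $\Omega^\vee$. So $\cG(eA)$ and $\cG^\vee(eA)$ are globally generated, and
$$h^0(\cG(bA))\ge\rho\,h^0((b-e)A).$$
On the flag bundle $Fl$ of $\Omega$, let $L_\mu$ be the line bundle with direct image $\cG$. Then $L_\mu(eA)$ is a quotient of the pull-back of $\cG(eA)$, hence nef. Choose $j_0\ge0$ with $-K_{Fl}+j_0A$ ample. Kodaira vanishing gives $H^1(\cG(jA))=0$ for $j\ge e+j_0$. On a smooth $Z'\in|A|$, the bundle $\cG|_{Z'}$ injects into $\cO_{Z'}(eA)^{\oplus\rho}$. The restriction sequences therefore give
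$$h^1(\cG(bA))\le\rho\sum_{j=1}^{e+j_0}h^0(Z',(e+j)A)\le\rho\Bigl(\frac{A^q}{q!}(2e)^q+O(M^{q-1})\Bigr).$$
The error is uniform over the summands of $W$, since $e=O(M)$.

The function $h^0-h^1$ is superadditive in short exact sequences. So the dimension we seek is at least
$$\dim W\cdot\Bigl(\frac{A^q}{q!}\bigl(\tfrac12(4u)^q-(2u)^q\bigr)-O(M^{q-1})\Bigr),$$
which is positive for large $M$.
\end{proof}

\subsection{Removing the base locus}

We return to $Z=Z_{F,G}$. A $k$-jet on $Z^\circ$ consists of a $k$-jet $\gamma$ of $\PP^n\setminus\{FG=0\}$, a value $w\in\C^*$, and a vector $\ell=(\ell_1,\dots,\ell_k)$, where $\ell_j=(\log w)^{(j)}$. Call $\gamma$ \emph{regular} if $\gamma'(0)\ne0$. Given $a,b$, put
$$\Theta=a(D^\circ-\Phi)+bqA_\Sigma.$$
This divisor does not meet $Z^\circ$. We regard sections of $\cO(-sH+\Theta)$ as rational sections of $\cO(-sH)$ with poles bounded by $\Theta$.

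\begin{proposition}\label{free}
There is $C_1=C_1(n)$ such that for all large $d$ there are positive integers $k,a,b,s$ with
$$b\le\frac{C_1a}{\log d},\qquad s\ge\Bigl(1-\frac{C_1}{\log d}\Bigr)ad,$$
and a dense Zariski open set $\mathcal V$ of triples $(F,G,x)\in\mathcal P\times\PP^n$ with $F(x)G(x)\ne0$, having the following property. For each $(F,G)$, the pull-back of $\cO(-sH+\Theta)$ to $J_k(Z,\partial)$ has finitely many nonzero sections of the form $w^{p_\alpha}Q_\alpha(\gamma,\ell)$, such that the $Q_\alpha$ have no common zero with $\gamma$ regular and $(F,G,\gamma(0))\in\mathcal V$.
\end{proposition}

\begin{proof}
Take $k=\lfloor d^{1/4}\rfloor$ and $c=k(k+1)$. Let
$$\cJ\subset\mathcal P\times J_k(\PP^n)\times J_k(\Sigma,\partial)$$
be the union of the $J_k(Z_{F,G},\partial)$. It is smooth and irreducible.

Apply Proposition \ref{morse} to each $Z_{F,G}$. Since $\mathcal P$ is not a countable union of proper closed subsets, semicontinuity shows that one value of $M$, as large as we wish, works for all pairs. By generic base change we obtain, over a dense open subset of $\mathcal P$, a nonzero section $P$ on $\cJ$, of weighted degree $M$, of the bundle
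$$\cO\bigl(-(a(d-n-1)-bqd)H+\Theta\bigr).$$
The action $(v,w)\mapsto(\lambda^{-2}v,\lambda w)$ of $\C^*$ preserves $Z$, $\partial$ and $\Theta$. After translating $P$ by this action, we may assume that it does not vanish identically on $w=1$. Let $\mathcal V$ be the set of triples with $F(x)G(x)\ne0$ for which $P$ is defined, and is not identically zero on the jets of $Z_{F,G}$ at $(x,1)\in Z^\circ$. Put
$$s=a(d-n-1)-bqd-cM.$$
We have $b/a=O(1/\log d)$ and $cM/a=O(d^{3/4})$, with constants depending only on $n$. This gives the two inequalities. We now construct vector fields along which to differentiate $P$.

\emph{Interpolation.} Represent $\gamma$ by a vector $x(t)$ with entries in $\C[t]/(t^{k+1})$, defined up to a unit. Fix two of the coordinates, say $X_0,X_1$. Let $\Delta$ be the determinant of the evaluation map from binary forms of degree $k$ in $X_0,X_1$ to $\C[t]/(t^{k+1})$. Multiplying $x(t)$ by a unit $\lambda(t)$ multiplies $\Delta$ by $\lambda(0)^c$. So $\Delta$ is a section of $\cO(cH)$ on $J_k(\PP^n)$. It is nonzero whenever
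\begin{equation}\label{wr}
(x_0x_1'-x_1x_0')(0)\ne0.
\end{equation}
Let $\mm$ be a monomial of degree $k$ in $X_0,\dots,X_n$, and $0\le j\le k$. Cramer's rule gives a binary form $\Lambda_j\mm$ of degree $k$, whose coefficients are sections of $\cO(cH)$ on $J_k(\PP^n)$, and whose value on $x(t)$ is $\Delta t^j\mm(x(t))$. For each monomial of degree $d$ choose a factorization $\mm_1\mm$ with $\deg\mm=k$, and put $\Lambda_j(\mm_1\mm)=\mm_1\Lambda_j\mm$. By linearity we get operators on $V_d$ with
$$(\Lambda_jL)(x(t))=\Delta\,t^jL(x(t))\qquad(L\in V_d).$$

When (\ref{wr}) holds, the kernel of $L\mapsto L(x(t))$ on $V_d$ is spanned by the forms
\begin{equation}\label{ker}
\mm_1(\Delta\mm-\Lambda_0\mm),\qquad \mm_3(x(0))\,\mm_2\,(x_1(0)X_0-x_0(0)X_1)^{k+1},
\end{equation}
where $\mm,\mm_1,\mm_2,\mm_3$ are arbitrary monomials of degrees $k$, $d-k$, $d-k-1$, $c-k-1$. Indeed, modulo forms of the first kind every form is binary. A binary form in the kernel vanishes to order $k+1$ at $[x_0(0):x_1(0)]$.

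\emph{Vector fields.} Write $y(t)$ for the jet in $\Sigma$. Consider the following infinitesimal variations, in which the components not mentioned are zero.

\medskip
(i) $\delta x(t)=\Delta t^j\xi(x(t))$, $\delta F=-\Lambda_j(\xi F)$, $\delta G=-\Lambda_j(\xi G)$, where $1\le j\le k$ and $\xi=X_i\,\partial/\partial X_{i'}$.

(ii) $\delta y(t)=\Delta t^j\zeta(y(t))$, $\delta F=(\zeta\psi/\psi)\Lambda_jF$, where $1\le j\le k$ and $\zeta$ is $v\,\partial/\partial v$ or $w\,\partial/\partial w$. Here $\zeta\psi/\psi$ is the constant $1$ or $2$.

(iii) $\delta F=\Lambda_jF$, $\delta G=\Lambda_jG$, where $0\le j\le k$.

(iv) $\delta F$, or $\delta G$, is one of the forms (\ref{ker}).

\medskip
These are global vector fields on $\mathcal P\times J_k(\PP^n)\times J_k(\Sigma,\partial)$ with values in $\cO(cH)$. For (ii), note that the logarithm of each toric coordinate varies by a constant times $\Delta t^j$, which is regular on ordinary and on logarithmic jets. All the fields are vertical over $\PP^n\times\Sigma$.

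Over the open torus, $\cJ$ is defined by the vanishing of $F(x(t))-\psi(y(t))G(x(t))$ in $\C[t]/(t^{k+1})$. Each field sends this element to a multiple of itself. So the fields are tangent to $\cJ$ there, hence everywhere.

Consider a point of $\cJ$ over $Z^\circ$ satisfying (\ref{wr}), and the fibre $\cJ_0$ of $\cJ\to\PP^n\times\Sigma$ through it. This fibre is smooth at the point, because $F\mapsto F(x(t))$ is surjective. We claim that the fields span its tangent space. Subtracting fields (i) and (ii) from a tangent vector, we may assume $\delta x(t)=0$ and $\delta y(t)=0$. Then
$$\frac{\delta F(x(t))}{F(x(t))}=\frac{\delta G(x(t))}{G(x(t))},$$
and the fields (iii) make this common value zero. What remains is spanned by (iv). As the pair of coordinates varies, this covers all regular $\gamma$.

\emph{Differentiation.} Since the fields are vertical, they act on sections of any line bundle pulled back from $\PP^n\times\Sigma$, and each adds $cH$ to the twist. Take a point with $w=1$, $\gamma$ regular and $(F,G,\gamma(0))\in\mathcal V$. The fibre $\cJ_0$ contains the affine space of jets of $Z_{F,G}$ at $(\gamma(0),1)$, on which $P$ is a nonzero polynomial of degree at most $M$. So $P|_{\cJ_0}$ vanishes to order at most $M$ at our point. Hence some derivative of $P$ of order $i\le M$ along the above fields is nonzero there.

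Take all derivatives of all orders $i\le M$, multiply them by all monomials of degree $c(M-i)$ in $x(0)$, and fix $(F,G)$. This gives finitely many sections of $\cO(-sH+\Theta)$. Expand them in powers of $w$. Each term is a linear combination of $\C^*$-translates, so it is again a section. The nonzero terms are the required $w^{p_\alpha}Q_\alpha$.
\end{proof}

\subsection{Counting the transverse intersections}

\noindent{\bf First step: curves through a general point of $\PP^{2N}$.}

\medskip
Let $f:\C\to\PP^n$ be nonconstant, and suppose that $(F,G,f(z))\in\mathcal V$ for some $z$. We prove (\ref{ineq}) for $f$.

\emph{A pointwise bound.} Write $\lambda_L$ for a Weil function of a divisor $L$ on $\Sigma$. Since $A_\Sigma$ is invariant, there is $C_0=C_0(n)$ such that on the open torus
\begin{equation}\label{weil}
q\lambda_{A_\Sigma}\le C_0\bigl(\bigl|\log|w|\bigr|+\bigl|\log|\psi|\bigr|\bigr)+O(1).
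\end{equation}
For a jet on $Z^\circ$, let $\Xi$ be $2$ plus the sum of the absolute values of the derivatives of orders $1,\dots,k$ of $\log w$, of $\log\psi$, and of the $x_i/x_j$, where $j$ is chosen with $|x_j(0)|$ maximal. Locally on the compact manifold $Z$, the product of $w^{p_\alpha}Q_\alpha$ with an equation of $\Theta$ is a polynomial in these derivatives with bounded coefficients. Viewing $Q_\alpha$ as homogeneous of degree $-s$ in $x$, we get
\begin{align*}
\log\bigl(|w|^{p_\alpha}|Q_\alpha|\,\|x\|^s\bigr)&\le\lambda_\Theta+O(\log\Xi)\\
&\le a\lambda_{D^\circ}+C_0b\bigl(\bigl|\log|w|\bigr|+\bigl|\log|\psi|\bigr|\bigr)+O(\log\Xi).
\end{align*}
The $\C^*$-action changes $w$ arbitrarily and leaves $Q_\alpha$, $\psi$ and $\Xi$ unchanged. Letting $w$ tend to $0$ and to $\infty$, and using (a), we find $|p_\alpha|\le C_0b$. Taking instead $w=1/\psi$, and using (c), we find
\begin{equation}\label{point}
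\log|Q_\alpha|+s\log\|x\|\le3C_0b\,\bigl|\log|\psi|\bigr|+O(\log\Xi).
\end{equation}

\emph{Lifting the curve.} From now on $\psi$ also denotes the meromorphic function $F(f)/G(f)$. Let $e(z)$ be its order at $z$. For a given radius $r$, put
$$w(z)=\prod_{|z_0|\le r,\ e(z_0)>0}(z-z_0)^{\lfloor e(z_0)/2\rfloor},\qquad v=\psi/w^2.$$
Near the closed disc of radius $r$, the pair $(v,w)$ takes values in $U$. So $(f,v,w)$ is a holomorphic map to $Z\setminus\partial$. Evaluating the $Q_\alpha$ on its jets gives meromorphic functions $Q_\alpha(z)$. By (b), (\ref{weil}) and the bound on $p_\alpha$, their pole orders are at most
$$a\lceil\max(e,0)/2\rceil+3C_0b\,|e|.$$
Let $\cN^\flat$ be the counting function of the zeros of $\psi$, with weights $\lceil e/2\rceil$.

\emph{Error terms.} Let $n_0(r)$ be the number of zeros of $\psi$ in $|z|\le r$, with multiplicity. Then $\log(2+n_0(r))=S(r)$. This is clear if $f$ is rational. Otherwise $\log r=o(T(r))$, and we use
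$$n_0(r)\log(r'/r)\le dT(r')+O(1),\qquad r'=r+1/T(r),$$
together with Borel's lemma $T(r')\le2T(r)$.

We have $|\ell_j(z)|^{1/2j}=O(\sum|z-z_0|^{-1/2})$, the sum being over the zeros of $w$ with multiplicity. By concavity of the logarithm, $\langle\log^+|\ell_j|\rangle_r=O(\log(2+n_0(r)))$. The lemma on the logarithmic derivative applies to $\psi$ and to the nonzero $f_i/f_j$. Hence $\langle\log\Xi\rangle_r=S(r)$.

The points where $f$ is not an immersion, or where $(F,G,f(z))\notin\mathcal V$, form a discrete set. Fix a circle $|z|=r_0$ avoiding them. Locally on the variety of regular jets over $\mathcal V$, the $Q_\alpha$ generate the unit ideal among polynomials in $\ell$, by the Nullstellensatz. So on this circle $\log\max_\alpha|Q_\alpha|\ge-O(\log(2+\|\ell\|))$, with a constant independent of $r$. There $\|\ell\|=O(n_0(r))$. Therefore
$$\langle\log\max_\alpha|Q_\alpha|\rangle_{r_0}\ge-S(r).$$

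\emph{Conclusion.} By Jensen's formula, this mean is at most $\langle\log\max_\alpha|Q_\alpha|\rangle_r$ plus the counting function of the poles, up to $O(1)$. Insert (\ref{point}) and the bound on the pole orders. The sum of $\langle|\log|\psi||\rangle_r$ and of the counting functions of the zeros and poles of $\psi$ is $2T(r,\psi)+O(1)\le2dT(r)+O(1)$. We obtain
$$sT(r)\le a\,\cN^\flat(r)+6C_0b\,d\,T(r)+S(r).$$
By Proposition \ref{free}, with $C_2=C_1(1+6C_0)$,
$$\Bigl(1-\frac{C_2}{\log d}\Bigr)d\,T(r)\le\cN^\flat(r)+S(r).$$
At a zero of $\psi$, let $e_0\ge e$ be the order of $F(f)$. If $e_0\ge2$, then $\lceil e/2\rceil\le\frac23e_0$. If $e_0=1$, the point is counted by $\cN^\pitchfork$. The first main theorem thus gives
$$\cN^\flat(r)\le\tfrac23\,d\,T(r)+\tfrac13\,\cN^\pitchfork(r)+O(1).$$
This proves (\ref{ineq}) for any $C_N\ge3C_2$. We fix such a $C_N$, large enough that Proposition \ref{free} applies whenever $\log d>C_N$.

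\medskip
\noindent{\bf Second step: all curves in $\PP^N$.}

\medskip
Call a pair $(F,G)$ on a projective space \emph{bad at $x$} if $F(x)G(x)\ne0$ and some nonconstant entire curve through $x$ violates (\ref{ineq}). This notion is invariant under linear changes of coordinates, and under scaling $F$ and $G$ separately. Let $o=[1:0:\dots:0]$, and let $\mathcal B_j$ be the Zariski closure of the set of pairs on $\PP^j$ that are bad at $o$. By the first step and homogeneity, $\mathcal B_{2N}$ is a proper subset.

We claim that $\mathcal B_N$ has codimension at least $N+1$. Suppose that a component $\mathcal C$ has codimension at most $N$. Take a smooth point $\Psi=(F,G)$ of $\mathcal C$ with $F(o)G(o)\neq0$. Its tangent space contains $(F,0)$ and $(0,G)$, so the normal space is spanned by pairs vanishing at $o$. We can therefore span it by $N$ products $L_i\Psi_i$, where $L_i$ is a linear form vanishing at $o$ and $\Psi_i\in V_{d-1}^2$.

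For $\tau\in\C^N$, consider the linear embedding
$$\iota_\tau:\PP^N\to\PP^{2N},\qquad X\mapsto[X:\tau_1L_1(X):\dots:\tau_NL_N(X)],$$
which sends $o$ to $o$. For $\widetilde\Psi_0=\Psi+\sum X_{N+i}\Psi_i$, the map $\tau\mapsto\iota_\tau^*\widetilde\Psi_0$ is transverse to $\mathcal C$ at $0$. By the implicit function theorem, every pair $\widetilde\Psi$ near $\widetilde\Psi_0$ satisfies $\iota_\tau^*\widetilde\Psi\in\mathcal C$ for some $\tau$. Now $\iota_\tau^*$ is a surjective linear map, and a pair whose restriction is bad at $o$ is itself bad at $o$. So $(\iota_\tau^*)^{-1}\mathcal B_N\subset\mathcal B_{2N}$. Thus $\mathcal B_{2N}$ contains a neighbourhood of $\widetilde\Psi_0$, a contradiction.

Letting $x$ vary in $\PP^N$ lowers the codimension by at most $N$. So there is a dense Zariski open set $\mathcal U\subset V_d^2$ of pairs that are bad at no point. For these pairs, (\ref{ineq}) holds for every nonconstant $f$ with $F(f)G(f)\not\equiv0$.

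It remains to exclude curves in $\{FG=0\}$. For general $F$, the forms $L$ with $(F+L,L)\in\mathcal U$ make up a dense open set. If $f$ is nonconstant and $F(f)\equiv0$, choose such an $L$ with $L(f)\not\equiv0$. For the pair $(F+L,L)$ we then have $\cN^\pitchfork\equiv0$, contradicting (\ref{ineq}). The same applies to $G$. This proves Theorem \ref{smt}, and with it Theorem \ref{main}. \qed

\end{document}
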